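\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\sect}[1]{\bigskip\par\noindent{\bf #1}\par\nopagebreak}
\newcommand{\sub}[1]{\medskip\par\noindent{\it #1}\ }
\newenvironment{stmt}[1]{\par\noindent{\sc #1}\ \slshape}{\par}
\newenvironment{pf}[1][Proof]{\par\noindent{\sc #1:}\ }{\hfill$\blacksquare$\par}

\begin{document}

\begin{center}
{\LARGE Surfaces and separation of variables}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
{\sc Abstract}: We construct spectral curves, and surfaces containing
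them, for integrable systems which are not given with a Lax pair. An
algebraically completely integrable system admits an algebraic
separation of variables exactly when its phase space is, up to finite
covers, a symplectic product of surfaces. In particular, every such
system on a cotangent bundle separates. For a Lagrangian fibration of a
projective hyperk\"ahler $2n$-fold over $\PP^n$ no surface is given in
advance. We show that the system always has rank two, so that on a
generically finite cover the symplectic form is a sum of $n$ closed
holomorphic forms of rank two. If the Fujiki constant of $c_{2n-2}$ is
non-zero, as it is for $n\le3$ and for all the known deformation types,
these forms come from a projective surface. This answers two questions
of Voisin for these manifolds.
\end{quote}

\sect{1. Introduction}

Many integrable systems are symmetric products of surfaces in disguise.
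For the systems on loop algebras and loop groups of $GL(N,\C)$, and for
the generalised Hitchin systems, the spectral curves lie in a Poisson
surface. The phase space is birationally symplectomorphic to a Hilbert
scheme of that surface, or to a reduction of one, and the Liouville tori
become symmetric products of the curves. This was shown for the rational
$r$-matrix by Adams, Harnad and Hurtubise [AHH]. Hurtubise and Markman
[HM2] completed the list with the trigonometric and elliptic Sklyanin
brackets.

Sklyanin [Sk] has argued that separation of variables, understood
broadly enough, should be the most universal way of solving integrable
systems. The general constructions, however, begin with a curve,
normally supplied by a Lax pair. For a family of Jacobians or of Prym
varieties, Hurtubise [H] and Hurtubise and Markman [HM1] isolated the
condition which produces a surface, at least locally: the symplectic
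form, pulled back to the family of curves by the Abel map, should have
{\it rank two}. Our purpose is to find such curves, and the surface,
when all that is given is the integrable system.

A birational separation would force compact Liouville tori to be
Jacobians, which in general they are not. We therefore allow the
separated variables to be algebraic functions. Call two varieties with
generically symplectic forms {\it isogenous} if they have a common
generically finite cover on which the two forms agree. A {\it separation
of variables} for an integrable system $\pi:(X,\omega)\to B$ with $n$
degrees of freedom is an isogeny with a product of surfaces
$(S_i,\sigma_i)$,
\[
X\xleftarrow{\ \varphi\ }Z\xrightarrow{\ \psi\ }S_1\times\dots\times S_n,
\qquad \varphi^*\omega=\sum_{i=1}^n\psi_i^*\sigma_i, \tag{1.1}
\]
such that the general fibre of $Z\to B$ has a one dimensional image in
each $S_i$. If $x_i,y_i$ are coordinates on $S_i$ and $H_j$ are the
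Hamiltonians, these images are the spectral curves
$\Phi_i(x_i,y_i,H_1,\dots,H_n)=0$ of [Sk], with $\Phi_i$ algebraic. Our
first result says that separability does not depend on the Hamiltonians.

\begin{stmt}{Theorem (1.2)}
An algebraically completely integrable system admits a separation of
variables if and only if its phase space is isogenous to a product of
surfaces. The separation can be carried out on these same surfaces.
\end{stmt}

This applies to every algebraically completely integrable system on a
cotangent bundle, on a generic coadjoint orbit of any linear algebraic
group, or on a symplectic cluster variety.

The harder case is that of a compact phase space, which comes with no
surface at all. Here the problem meets two questions of Voisin [V]. Let
$X$ be a projective hyperk\"ahler (irreducible holomorphic symplectic)
manifold of dimension $2n$. Is $\omega$, on some generically finite
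cover, a sum of $n$ closed holomorphic forms of rank two? Is $X$ {\it
surface decomposable}, that is, does (1.1) hold with projective surfaces
and holomorphic forms? Our main result is the following.

\begin{stmt}{Theorem (1.3)}
Let $X$ be a projective hyperk\"ahler manifold of dimension $2n\ge4$,
with an ample class $h$, and let $\pi:X\to\PP^n$ be a Lagrangian
fibration.

\noindent a) The system has rank two: the relative Albanese variety of
$\pi$ contains a family of curves, generating its general fibre, on
whose total space the symplectic form has rank two. There is a smooth
projective generically finite cover $\varphi:Z\to X$ with
$\varphi^*\omega=\eta_1+\dots+\eta_n$, where the $\eta_i$ are closed
holomorphic forms of generic rank two which vanish on the general fibre
of $Z\to\PP^n$.

\noindent b) If $\int_Xc_{2n-2}(X)\,h^2\ne0$, the system admits a
separation of variables in which all the $(S_i,\sigma_i)$ are one smooth
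projective surface $S$ with a holomorphic two-form. In particular, $X$
is surface decomposable, and is isogenous to $\mathrm{Hilb}^n(S)$.

\noindent c) The hypothesis of b) holds if $n\le3$, and if $X$ is of
$K3^{[n]}$, generalised Kummer, $OG6$ or $OG10$ type.
\end{stmt}

The base of a Lagrangian fibration is $\PP^n$ if it is smooth [Hw]. The
recent preprints [O, Li] show that it is always $\PP^n$. We do not know
whether the hypothesis of b) holds for every deformation type when
$n\ge4$; part a) does not need it.

The closest earlier work is [V]. Voisin finds surface decompositions for
most of the explicitly constructed families of hyperk\"ahler manifolds.
She also shows that a ``triangle variety'', such as the graph of the
addition law of a Lagrangian fibration, turns a suitably placed
algebraically coisotropic subvariety of dimension $n+1$ into a surface
decomposition. The addition step in sections 2 and 3 is this idea, which
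also underlies [H, HM1]. Theorem (1.2) follows from it once one notices
that Darboux coordinates provide the coisotropic subvarieties.

The substance of Theorem (1.3) is the construction of such a subvariety
with no explicit model of $X$. The preimage in $X$ of a general line has
only one holomorphic two-form, so there are many sections over lines.
The sections over those lines which meet a fixed curve $\Gamma$ sweep
out the spectral curves. The surface is algebraic if the fibres over
$\Gamma$ are sufficiently degenerate, and the class $c_{2n-2}$ forces
such a $\Gamma$ to exist. The recent preprint [B2] also uses parabolic
cohomology to construct a surface, in high dimensions, in order to bound
the second Betti number.

Section 2 contains the proof of Theorem (1.2). In section 3 we reduce
Theorem (1.3) to the existence of a family of spectral curves. Section 4
constructs the family, and section 5 the surface. Section 6 gives
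examples showing that both hypotheses of Theorem (1.2) are needed.

\sect{2. Darboux coordinates and separation of variables}

Varieties are complex and irreducible. An {\it integrable system} is a
dominant morphism $\pi:X\to B$ of smooth varieties, of dimensions $2n$
and $n$, together with an algebraic symplectic form $\omega$ for which
the general fibre $X_b$ is Lagrangian. For $\xi\in T^*_bB$, let $v_\xi$
be the vector field along $X_b$ dual to $\pi^*\xi$. These fields are
tangent to $X_b$, and commute.

We call the system {\it algebraically completely integrable} if, after
an \'etale base change and passage to an open subset of $X$, there are a
smooth commutative group scheme $G\to B$ and an \'etale $B$-morphism
\[
u:X\longrightarrow G \tag{2.1}
\]
which carries the $v_\xi$ to invariant vector fields. The usual
condition, that the general fibre be open in an abelian variety or
another commutative algebraic group on which the flows are linear,
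implies this one by spreading out. Note that (2.1) is inherited by
generically finite covers of $X$.

\begin{pf}[Proof of Theorem (1.2)]
One direction is part of the definition. For the other, replace $X$ by
an open subset of a cover, so that there is an \'etale symplectic map
$(\mathrm{pr}_i):X\to\prod S_i$. Fix a general point $x_0$, and \'etale
coordinates $q_i,p_i$ on $S_i$ centred at $\mathrm{pr}_i(x_0)$. A
Lagrangian subspace is transverse to at least one of the $2^n$
coordinate Lagrangian subspaces [A, \S41]. After exchanging some of the
$q_i$ and $p_i$, the map $(q,\pi):X\to\C^n\times B$ is therefore \'etale
at $x_0$. Set
\[
\Lambda=\{q=0\},\qquad W_i=\{q_j=0\ \text{ for all } j\ne i\}.
\]
Then $\Lambda$ is Lagrangian, and $W_i$ is a family of curves over $B$
with
\[
\omega|_{W_i}=\mathrm{pr}_i^*\sigma_i. \tag{2.2}
\]
In $X\times_B\Lambda\times_BW_1\times_B\dots\times_BW_n$, consider the
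algebraic equation
\[
u(x)-u(w_0)=\sum_{i=1}^n\big(u(w_i)-u(w_0)\big). \tag{2.3}
\]
Its solution set is smooth of dimension $2n$ at $(x_0,\dots,x_0)$. Let
$Z$ be the component through this point. Put $\varphi=x$ and
$\psi_i=\mathrm{pr}_i(w_i)$. The tangent lines at $x_0$ of the curves
$W_i\cap X_b$ are independent, so $\varphi$ is \'etale there.

Now take coordinates $b_j$ on $B$, and let $t_j$ be the times of their
Hamiltonian flows, measured from $\Lambda$. As $\Lambda$ is Lagrangian,
$\omega=\sum db_j\wedge dt_j$ near $x_0$, with a suitable choice of
sign. Equation (2.3) reads $t(x)=\sum_it(w_i)$. Hence, by (2.2),
\[
\varphi^*\omega=\sum_{i,j}db_j\wedge dt_j(w_i)=\sum_iw_i^*\omega
=\sum_i\psi_i^*\sigma_i .
\]
This form is generically non-degenerate, so $\psi$ is dominant and
generically finite. Finally, $\psi_i$ maps $Z_b$ into the curve
$\mathrm{pr}_i(W_i\cap X_b)$.
\end{pf}

\noindent{\sc Remark.} On $\C^{2n}$, with the $q_i$ independent on the
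level sets, the recipe is explicit. The $i$-th spectral curve is found
by setting $q_j=0$ for $j\neq i$ in the equations $H(q,p)=b$, and
eliminating the $p_j$, $j\ne i$.

\begin{stmt}{Corollary (2.4)}
Every algebraically completely integrable system on one of the following
spaces admits a separation of variables:

\noindent a) a cotangent bundle;

\noindent b) a coadjoint orbit of maximal dimension of a connected
linear algebraic group;

\noindent c) a torus with a non-degenerate form
$\sum r_{ij}\,d\log z_i\wedge d\log z_j$, $r_{ij}\in\Q$.

\noindent The surfaces are $(\C^2,dy\wedge dx)$ in a) and b), and
$((\C^*)^2,d\log y\wedge d\log x)$ in c).
\end{stmt}

\begin{pf}
For a), take \'etale coordinates on the base. For c), take a symplectic
basis over $\Q$. In case b), let $K$ be the group and $\nu$ a point of
the orbit. There is a polarisation $\fp$ at $\nu$ [Di, 1.12.16]. It is
the Lie algebra of a connected algebraic subgroup $P$, because its
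algebraic hull has the same derived algebra, and so is still isotropic.
Let $s$ be an \'etale local section of $K\to K/P$. For $k=sp$, with
$p\in P$,
\[
\langle\nu,k^{-1}dk\rangle=\langle \mathrm{Ad}^*_p\nu,s^{-1}ds\rangle
+\langle\nu,p^{-1}dp\rangle .
\]
The last term is closed. The first has the form $\sum p_i\,dq_i$, where
the $q_i$ are $n$ \'etale coordinates on $K/P$. The $q_i,p_i$ are then
algebraic Darboux coordinates on the orbit.
\end{pf}

\sect{3. Compact systems and spectral families}

In sections 3 to 5, $\pi:X\to B=\PP^n$ is as in Theorem (1.3), and
$U\subset B$ is the set of regular values. We use three results of
Matsushita [Ma1, Ma2, Ma3].

\noindent(3.1) {\it The map $\pi$ is flat, and every component of every
fibre is Lagrangian.}

\noindent(3.2) {\it $R^i\pi_*\cO_X\cong\Omega^i_B$.} These sheaves are
locally free, so they commute with base change.

\noindent(3.3) {\it For $b\in U$, the restriction
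$H^2(X,\Q)\to H^2(X_b,\Q)$ has rank one.} By the global invariant cycle
theorem [De], the monodromy invariant classes in $H^2(X_b,\Q)$ are thus
the multiples of $h$.

Let $A\to U$ be the relative Albanese variety. It has no proper non-zero
abelian subscheme, since such a subscheme and its complement would give
two independent invariant classes. The flows of the $v_\xi$ identify $A$
with the quotient of $T^*U$ by a lattice of closed holomorphic
one-forms. The canonical form of $T^*U$ descends to a symplectic form
$\omega_A$, which is additive along the fibres. A local Lagrangian
section identifies $(X,\omega)$ with $(A,\omega_A)$. Therefore, if
$x_k:R\to X$ are maps lying over one map $R\to U$, and the $m_k$ are
integers with sum zero, then the map $a=\sum m_kx_k:R\to A$ satisfies
\[
a^*\omega_A=\sum m_k\,x_k^*\omega . \tag{3.4}
\]
Taking $R=X\times_UX$ shows that $\omega_A$ is algebraic. We note two
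other consequences.

\noindent(3.5) {\it If $R$ is smooth and projective, the pull-back of
$\omega_A$ by a rational map $R\dashrightarrow A$ is holomorphic on
$R$.} Indeed, on a generically finite cover of $R$ the map is a
difference $x_1-x_2$.

\noindent(3.6) {\it There is a dominant, generically finite map
$X\dashrightarrow A$ over $U$ which pulls $\omega_A$ back to a positive
multiple of $\omega$.} Choose a multisection $\Sigma\subset X$ of degree
$d$, and send $x\in X_b$ to $d\cdot x-\Sigma_b$. By (3.4), the pull-back
differs from $d\cdot\omega$ by the trace of $\omega|_\Sigma$. This trace
is a holomorphic form on $\PP^n$, and so vanishes.

A {\it spectral family} is a subvariety $W\subset A$ of dimension $n+1$,
dominating $U$, on which $\omega_A^2=0$. The form $\omega_A$ has rank at
least $2k$ on a subvariety of dimension $n+k$, so its rank on $W$ is
exactly two. We say that $W$ is {\it algebraic} if the null foliation of
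$\omega_A|_W$ has algebraic leaves. The leaves are then the general
fibres of a rational map $\kappa:W\dashrightarrow S$ onto a smooth
projective surface, and $\omega_A|_W=\kappa^*\sigma$. By (3.5), $\sigma$
is holomorphic.

\begin{stmt}{Proposition (3.7)}
If there is a spectral family, the conclusion of Theorem (1.3) a) holds.
If there is an algebraic one, so does the conclusion of b).
\end{stmt}

\begin{pf}
Over the geometric generic point of $U$, consider the abelian subvariety
generated by the differences of points which lie on a common component
of the fibre of $W$. It is non-zero and Galois invariant, so it is
everything. For general $b$ we can therefore find points
$w_1,\dots,w_n$ of $W_b$, each general on its component, whose tangent
lines span $\Lie A_b$. Let $Z_0$ be the component of
$W\times_U\dots\times_UW$ through this point. The sum map $m:Z_0\to A$
is dominant and generically finite, and $m^*\omega_A=\sum
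w_i^*\omega_A$.

Let $Z$ be a smooth projective model of a dominating component of
$Z_0\times_AX$, formed using (3.6). Then $\varphi^*\omega=\sum\eta_i$,
with $\eta_i=d^{-1}w_i^*\omega_A$. These forms have rank two and vanish
on the general fibre. They are holomorphic by (3.5).

If $W$ is algebraic, set $\psi_i=\kappa\circ w_i$, and choose $Z$ so
that these maps are morphisms. We obtain (1.1) with
$\sigma_i=\sigma/d$, and $\psi$ is generically finite because $\omega$
is non-degenerate. The image of $Z_b$ under $\psi_i$ lies in the curve
$\kappa(W_b)$.
\end{pf}

\sect{4. Sections over lines}

By a section over a line $\ell\subset B$ we mean a section of $A$ over
$\ell\cap U\neq\emptyset$. Consider irreducible algebraic families of
such sections whose lines dominate the Grassmannian. We call a family
{\it moving} if its members sweep out a subset of $A$ of dimension
greater than $n$. We construct spectral families first when there is a
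moving family, and then when there is none.

\sub{4.a. Transport along a line.} The symplectic form on a family of
sections can be computed at any point of the lines, even in a singular
fibre.

\begin{stmt}{Lemma (4.1)}
Let a variety $R$ parametrise lines $\ell_r$, sections $s_r$ over them,
and points $t(r)\in\ell_r$, not necessarily in $U$. Let $P\to R$ be the
family of lines, and $s:P\dashrightarrow A$ the map defined by the
sections. After replacing $R$ by a smooth generically finite cover of an
open subset, there are lifts $x_k:R\to X$ of $t:R\to B$, signs
$\epsilon_k$, and an integer $d>0$, such that $d\cdot s^*\omega_A$ is
the pull-back to $P$ of
\[
\eta=\sum\epsilon_k\,x_k^*\omega . \tag{4.2}
\]
\end{stmt}

\begin{pf}
Choose a closed subvariety $\Sigma\subset P\times_BX$ which is
generically finite over $P$, of degree $d>0$. Let $\Sigma'$ be the
closure of its translate by $s$. Both are finite over the complement of
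a subset of codimension two in $P$. After shrinking $R$ they are finite
over $P$, and define two morphisms $P\to\mathrm{Sym}^dX$.

Each morphism from a smooth variety to $\mathrm{Sym}^dX$ induces a
regular two-form, the trace of $\omega$, and this construction commutes
with pull-back [Mu]. The difference of our two traces is a regular form
on $P$. By (3.4) it equals $d\cdot s^*\omega_A$ over $U$. A regular form
on a $\PP^1$-bundle comes from the base, so it can be computed by
restriction to the section $t$. On a cover of $R$ over which the two
zero-cycles along $t$ split into points, this restriction is (4.2).
\end{pf}

\sub{4.b. Lines meeting a curve.}

\begin{stmt}{Proposition (4.3)}
Suppose that there is a moving family, and let $\Gamma\subset B$ be any
irreducible curve. Then there is a family $R$ as in Lemma (4.1), with
$t:R\to\Gamma$ dominant, whose sections sweep out a dense subset of a
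spectral family $W_\Gamma$.
\end{stmt}

\begin{pf}
Let $\bar A\to B$ be a projective compactification of $A$. Let $\cT$ be
the closure of the moving family in the Chow variety of $\bar A$, and
let $\cU\subset\cT\times\bar A$ be the closure of the union of its
general members. Each $\tau\in\cT$ is a cycle of rational curves whose
push-forward to $B$ is a line $\ell_\tau$. The fibres of $A$ contain no
rational curves. Hence the part of the cycle lying in $A$, if non-empty,
is a section over $\ell_\tau$.

Let $b\in U$ be general, and let $\Lambda$ be a component of the fibre
of $\cU$ over $b$. It is projective, and has two morphisms
\[
e:\Lambda\to A_b,\qquad f:\Lambda\to\PP^{n-1},
\]
which record the value of the section at $b$ and the line through $b$.
The map $f$ is onto. As the family is moving, we can choose $\Lambda$ so
that $e$ is not constant. Let $\Gamma'\subset\PP^{n-1}$ be the curve of
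lines joining $b$ to $\Gamma$.

We claim that $e(f^{-1}(\Gamma'))$ is infinite. If not, and $\Theta$ is
ample on $A_b$, then $e^*\Theta$ is trivial on $f^{-1}(\Gamma')$. The
refined Gysin class $f^![\Gamma']$ is supported on this set, and
represents a positive multiple of $f^*c_1(\cO(1))^{n-2}\cap[\Lambda]$
[Fu, ch.~8]. Thus $e^*\Theta$ has degree zero on the preimage of a
general line of $\PP^{n-1}$. This preimage is irreducible by Bertini's
theorem, so $e$ contracts it to a point. But two general points of
$\Lambda$ lie on such a preimage, and $e$ is not constant. This proves
the claim.

The members of $\cT$ whose lines meet $\Gamma$ therefore sweep out a
constructible set with infinite fibre over a general $b$. Stratify the
set of pairs $(\tau,t)$ with $t\in\ell_\tau\cap\Gamma$. One irreducible
stratum $R$ is a family of sections sweeping out a dense subset of a
variety $W_\Gamma$ which dominates $U$ and has dimension at least $n+1$.

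Apply Lemma (4.1). By (3.1), each $x_k^*\omega$ vanishes on the fibres
of $t$. If $t$ were constant, $W_\Gamma$ would be isotropic, which its
dimension forbids. So $t$ is dominant, and $\eta$ is divisible by $dz$,
where $z$ is a local coordinate on $\Gamma$. Then $\omega_A^2=0$ on
$W_\Gamma$, and this forces $\dim W_\Gamma=n+1$.
\end{pf}

\sub{4.c. The case without moving families.} This case does occur, for
the Hilbert schemes of an elliptic K3 surface. We show that the spectral
curves can then be taken to be elliptic. Let $\VV$ be the local system
$R^1\pi_*\Q$ on $U$. For a line $\ell$, write $j$ for the inclusion of
$\ell\cap U$ in $\ell$.

\begin{stmt}{Lemma (4.4)}
If there is no moving family, the local system formed by the groups
$H^1(\ell,j_*\VV)$, for lines $\ell$ transverse to $B\setminus U$, is
constant.
\end{stmt}

\begin{pf}
Let $\ell$ be very general. A section over $\ell$ then belongs to a
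family dominating the Grassmannian. This family sweeps out an
irreducible multisection of $A$. By Bertini's theorem the multisection
stays irreducible over a general line, where it contains a section. It
thus has degree one. So every section over $\ell$ extends to $U$.

The variety $X_\ell=\pi^{-1}(\ell)$ is smooth. Since
$\Omega^1_B|_\ell=\cO(-2)\oplus\cO(-1)^{n-1}$, (3.2) gives
\[
h^2(X_\ell,\cO)=h^1(\ell,\Omega^1_B|_\ell)+h^0(\ell,\Omega^2_B|_\ell)=1 .
\]
As $\dim X_\ell>n$, the restriction of $\omega$ is non-zero, and so
spans $H^{2,0}(X_\ell)$. By the Lefschetz $(1,1)$ theorem,
$H^2(X_\ell,\Q)$ is spanned by $H^2(X,\Q)$ and divisor classes.

Let $D$ be a divisor class on $X_\ell$. The map
$\pi_1(\ell\cap U)\to\pi_1(U)$ is onto, so by (3.3) we can subtract a
rational multiple of $h$ to make $D$ vanish on $X_b$. A multiple of $D$
then defines a section of the relative $\mathrm{Pic}^0$ over
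$\ell\cap U$. The relative $\mathrm{Pic}^0$ is isogenous to $A$, so a
multiple of this section extends to $U$, and a further multiple comes
from a line bundle on $X$. Hence $H^2(X_\ell,\Q)$ is spanned by
$H^2(X,\Q)$ and the components of fibres.

By the local invariant cycle theorem and the Leray spectral sequence,
every element of $H^1(\ell,j_*\VV)\subset H^1(\ell\cap U,\VV)$ is
induced by a class in $H^2(X_\ell,\Q)$ which vanishes on the smooth
fibres. Over $\ell\cap U$, this class is the restriction of a class on
$X$. Thus $H^1(\ell,j_*\VV)$ lies in the image of $H^1(U,\VV)$, on which
monodromy acts trivially.
\end{pf}

\begin{stmt}{Lemma (4.5)}
Suppose that there is no moving family. Let $b\in U$, and let $\Pi$ be a
general plane through $b$. There is a line $\ell\subset\Pi$ through $b$
such that $A|_{\ell\cap U}$ contains a constant abelian subscheme
$F\times(\ell\cap U)$, with $F\ne0$.
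\end{stmt}

\begin{pf}
By semisimplicity and the theorem of the fixed part [De], it suffices to
find a line on which $\VV$ has non-zero invariants or, equivalently,
non-zero coinvariants. Suppose that there is none.

Let $\Pi'$ be the blow-up of $\Pi$ at $b$, and $g:\Pi'\to\PP^1$ the
pencil of lines. Let $K$ be the intersection complex of $\VV$ on $\Pi'$,
shifted so that it is generically $\VV$ in degree zero. Its only other
cohomology sheaf is in degree one, and has finite support. By the
blow-up formula, $\VV_b$ is a summand of $H^2(\Pi',K)$, so this group is
non-zero.

We compute it again using $g$. For every line of the pencil,
$H^2(\ell,K|_\ell)=H^2_c(\ell\cap U,\VV)$ is the space of coinvariants.
Hence $R^2g_*K=0$. The sheaf $R^0g_*K$ vanishes generically, so its
$H^2$ is zero. By the decomposition theorem [BBD], $R^1g_*K$ is the
direct sum of a sheaf with finite support and the direct image of its
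generic local system. This local system is constant by Lemma (4.4), so
$H^1(\PP^1,R^1g_*K)=0$. Therefore $H^2(\Pi',K)=0$, a contradiction.
\end{pf}

\begin{stmt}{Proposition (4.6)}
If there is no moving family, there is an algebraic spectral family.
\end{stmt}

\begin{pf}
Call a line as in Lemma (4.5) an $F$-line, regarding $F$ as an abelian
subvariety of $A_b$. By (3.5), the restriction of $\omega_A$ to
$F\times(\ell\cap U)$ extends holomorphically to $F\times\PP^1$. It
vanishes on the fibres $F$, and hence vanishes. In particular, the
direction of an $F$-line at $b$ lies in the annihilator
$F^\perp\subset T_bB$ of $\Lie F\subset T_b^*B$.

There are countably many $F\subset A_b$, and the sets of $F$-lines
together meet every general line of $\PP(T_bB)$. So for some $F$ the
Zariski closure of this set has codimension at most one. As $F^\perp$
has codimension $\dim F$, this $F$ is an elliptic curve, and the
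$F$-lines are Zariski dense in $\PP(F^\perp)$.

Let $U'\to U$ be a connected finite \'etale cover over which the
endomorphisms of the geometric generic fibre of $A$ are defined. For
very general $b$, the curve $F$ is a fibre of an elliptic subscheme
$\cF\subset A\times_UU'$. Locally on $U'$, the lattice of $\cF$ is
spanned by two closed one-forms, $da$ and $\tau\,da$. Thus $\tau$ is a
function of $a$. Writing the points of $\cF$ as $y\,da$, we have
\[
\omega_A|_{\cF}=\pm\,dy\wedge da . \tag{4.7}
\]
So the image of $\cF$ in $A$ is a spectral family.

By (4.7), $a$ is constant along each $F$-line through $b$. By density,
applied to the homogeneous terms of its Taylor series, $a$ is constant
on the hyperplane through $b$ tangent to $\ker da$. This last property
is a closed analytic condition on $b$, and there are only countably many
$\cF$. For one of them it therefore holds at every point of $U'$. The
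leaves of $da$ are then components of the preimages of hyperplanes, and
so are algebraic. Along such a leaf $\tau$ is constant, so $\cF$ becomes
a product over a finite cover of the leaf. The null leaves of (4.7) are
the constant sections of these products, and they are algebraic.
\end{pf}

Propositions (3.7), (4.3) and (4.6) prove Theorem (1.3) a).

\sect{5. Degenerate fibres and the surface}

It remains to choose the curve $\Gamma$ so that $W_\Gamma$ is algebraic.

\sub{5.a. The rank of a fibre.} For any $b\in B$, set
\[
\rho(b)=\min_{x\in X_b}\operatorname{rank}d\pi_x,\qquad
\fl_b=\{\xi\in T^*_bB:\ v_\xi\text{ has a zero on }X_b\}.
\]
The use of Borel's theorem in the next lemma is familiar from the study
of $\delta$-regularity [N].

\begin{stmt}{Lemma (5.1)}
The set $\fl_b$ is a linear subspace of codimension $\rho(b)$. There is
an isomorphism $H^1(X_b,\cO)\cong T_b^*B$ under which $\fl_b$ pulls back
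to zero on every smooth projective variety $N$ mapping to $X_b$.
\end{stmt}

\begin{pf}
Let $G$ be the smallest algebraic subgroup of the automorphism group of
the scheme $X_b$ whose Lie algebra contains the $v_\xi$. It is connected
and commutative. Let $G_0$ be its largest connected affine subgroup.

Stabilisers in $G$ are affine. Indeed, an anti-affine group acts
trivially on all the infinitesimal neighbourhoods of a fixed point. Its
fixed locus is thus open and closed, and $X_b$ is connected. So
$v_\xi\in\Lie G_0$ for $\xi\in\fl_b$. Conversely, $G_0$ has a fixed
point $x_0$ by Borel's theorem. Hence $\fl_b$ is the kernel of
$d\pi_{x_0}^*$, and it contains the kernel at every other point. This
proves the first statement.

Contracting $h\in H^1(X,\Omega^1_X)$ with $v_\xi$ defines a map
$\Omega^1_B\to R^1\pi_*\cO_X$, which is an isomorphism over $U$. By
(3.2) the two bundles have the same determinant, so the map is an
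isomorphism everywhere. Now let $x:N\to X_b$ be a morphism, and regard
$h$ as a line bundle. The pull-back of the class of $\xi$ is the
derivative along $v_\xi$ of the morphism $G\to\mathrm{Pic}(N)$,
$g\mapsto x^*g^*h$. This morphism is constant on the connected affine
group $G_0$.
\end{pf}

\begin{stmt}{Proposition (5.2)}
If $\rho\le1$ along $\Gamma$, the spectral family $W_\Gamma$ is
algebraic.
\end{stmt}

\begin{pf}
It suffices to show that the null leaves of the form $\eta$ of (4.2) are
algebraic. Replace $R$ by a smooth projective model on which the $x_k$
are morphisms. Let $t_0$ be a general point of $\Gamma$, with local
coordinate $z$, and let $N$ be a component of the fibre of $R$ over
$t_0$. Along $N$ we have $\eta=dz\wedge\alpha$, where $\alpha$ is a
non-zero holomorphic one-form on $N$. The null leaves in $N$ are those
of $\alpha$. Let $V$ be the image of the morphism of mixed Hodge
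structures
\[
\textstyle\sum\epsilon_kx_k^*:H^1(X_{t_0},\Q)\longrightarrow H^1(N,\Q).
\]
It is a Hodge substructure. Its $(0,1)$-part lies in the image of
$\sum\epsilon_kx_k^*:H^1(X_{t_0},\cO)\to H^1(N,\cO)$. By Lemma (5.1),
this image has dimension at most $\rho(t_0)$. Thus $\dim V\le2$.

We claim that $[\alpha]\in V\otimes\C$. The class of $\omega$ vanishes
on a resolution of $X_{t_0}$, by (3.1), and hence on $X_{t_0}$ itself
[De, III, 8.2.7]. So $\omega=d\theta$ for a smooth one-form $\theta$ on
a neighbourhood of $X_{t_0}$. Let $\gamma$ be a one-cycle on $N$,
continued to cycles $\gamma_z$ on the nearby fibres of $R$, and put
$\gamma_z'=\sum\epsilon_k\,x_k(\gamma_z)$. Cartan's formula gives
\[
\int_\gamma\alpha=\frac{\partial}{\partial z}\Big|_{z=0}
\int_{\gamma'_z}\theta . \tag{5.3}
\]
Suppose that $\gamma'_0$ is zero in $H_1(X_{t_0},\Q)$. The family of
fibres of $\pi$ over $\Gamma$ is topologically trivial near the general
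point $t_0$, so each $\gamma_z'$ bounds in its own fibre. We may take
all chains to be semialgebraic. As $\omega$ vanishes on every stratum of
a fibre, Stokes' theorem shows that the right hand side of (5.3) is
zero. This proves the claim.

So $V$ has rank two, and defines a map from $N$ onto an elliptic curve
from which $\alpha$ is pulled back. The leaves of $\alpha$ are
components of the fibres of this map.
\end{pf}

\sub{5.b. Existence of degenerate fibres.} Let $q$ be the
Beauville--Bogomolov form. By the Fujiki relations (see [BS]), there are
constants $C_k$, depending only on the deformation type of $X$, with
\[
\int_Xc_{2n-2k}(X)\,\beta^{2k}=C_k\,q(\beta)^k,\qquad\beta\in H^2(X,\C).
\tag{5.4}
\]
The hypothesis of Theorem (1.3) b) is that $C_1\ne0$. Let $L$ be the
pull-back of the hyperplane class. Then $q(L)=0$ and $q(L,h)>0$. Putting
$\beta=L+\varepsilon h$ and comparing the terms linear in $\varepsilon$,
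we find
\[
\int_Xc_{2n-2}\,L\,h=C_1\,q(L,h),\qquad
\int_Xc_{2n-2k}\,L^{2k-1}h=0\quad(k\ge2). \tag{5.5}
\]

\begin{stmt}{Proposition (5.6)}
If $C_1\ne0$, there is a curve in $B$ along which $\rho\le1$.
\end{stmt}

\begin{pf}
The set where $\rho\le1$ is closed. Suppose that it is finite, and let
$H$ be a general hyperplane, which avoids it. If $n=2$, then $\pi$ is
smooth over $H$. There $T_X$ is an extension of $\pi^*T_B$ by
$\pi^*\Omega^1_B$, so $c_2L=0$ and $C_1=0$.

Let $n\ge3$. Write $\PP(T^*B)$ for the bundle of lines in $T^*B$, and
$\mathcal P$ for its pull-back to $X$. Put $\zeta=c_1(\cO(1))$. The map
$\xi\mapsto\pi^*\xi$ is a section $s$ of the bundle
$E=\Omega^1_X\otimes\cO(1)$ on $\mathcal P$. Its zeroes lie over
$\PP(\fl)$, where $\fl=\bigcup_b\fl_b$. The Liouville form pulls back to
zero on the set $\{(x,\xi):d\pi_x^*\xi=0\}$. So the closed cone $\fl$ is
isotropic, and $\dim\PP(\fl)\le n-1$.

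Let $D\subset\PP(T^*B)$ be the intersection of the preimage of $H$ with
$n-3$ general divisors in the base point free system $|\cO(1)|$. Then
$C=D\cap\PP(\fl)$ has real dimension at most two. Over $C$, the
subspaces $\fl_b$ have real codimension at least four. A generic smooth
section $u$ of $T^*B\otimes\cO(-1)$ therefore avoids
$\fl_b\otimes\cO(-1)$ at every point of $C$.

The corresponding Hamiltonian field $v_u$ is a smooth section of $E^*$.
It is vertical, so $\langle s,v_u\rangle=0$; it is a cosection, in the
spirit of [KL]. Let $s'$ be the section of $E$ dual to $v_u$ under a
Hermitian metric. Then $s$ and $s'$ are orthogonal, and have no common
zero over $D$. So $s+s'$ vanishes nowhere over $D$, and
\[
0=\int_{\mathcal P}c_{2n}(E)\,\zeta^{n-3}L\,h
=\sum_{k}\int_{\mathcal P}c_{2n-2k}(X)\,\zeta^{\,n-3+2k}L\,h .
\]
We have used the vanishing of the odd Chern classes of $X$ in rational
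cohomology. The push-forward of $\zeta^{n-3+2k}$ to $X$ is $0$ for
$k=0$, is $1$ for $k=1$, and is a multiple of $L^{2k-2}$ for $k\geq2$.
By (5.5) the sum equals $C_1q(L,h)$, and so $C_1=0$.
\end{pf}

\begin{pf}[Proof of Theorem (1.3) b) and c)]
If there is no moving family, Proposition (4.6) gives an algebraic
spectral family. If there is one, take $\Gamma$ from Proposition (5.6),
and apply Propositions (4.3) and (5.2). In both cases, Proposition (3.7)
gives b).

For c), the Fujiki constant of $c_2$ is always positive, which settles
$n=2$. For $n=3$, that of $c_4$ is positive unless $b_2(X)=3$
[BS, \S2]. Here $b_2(X)\ge4$, because $\omega,\bar\omega,L,h$ are
independent. This includes $OG6$. For $OG10$, the Fujiki constant of
$c_8$ is computed in [BS, \S4], and is positive.

For the two series, let $T$ be a K3 or abelian surface, and let a class
$\beta\in H^2(T,\Q)$ also denote the class it induces on $T^{[m]}$. Then
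\[
\sum_mz^m\int_{T^{[m]}}c(T^{[m]})\,e^\beta=
\exp\Big(\frac{\beta^2}2\sum_{k\ge1}k\Big(\sum_{d|k}d\Big)z^k\Big)
\prod_{k\ge1}(1-z^k)^{-\chi(T)} .
\]
For K3 surfaces this is [COT, Theorem 4.2]. The abelian case follows
from the multiplicative universality of such series [EGL]. Take $\beta$
ample. For a K3 surface, the term of degree two in $\beta$ shows that
$C_1\neq0$. For an abelian surface, put $m=n+1$, and let $K$ be the
generalised Kummer variety. Under the \'etale cover
$T\times K\to T^{[m]}$, the class $\beta$ pulls back to
$m\beta+\beta|_K$. The term of degree four in $\beta$, which is
positive, is therefore a multiple of $\int_Kc_{2n-2}(K)\,(\beta|_K)^2$.
Again $C_1\ne0$.
\end{pf}

\noindent{\sc Remarks.} 1) The Chern class serves only to find the curve
$\Gamma$. The conclusion of b) holds as soon as infinitely many fibres
contain a point at which $d\pi$ has rank at most one.

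2) Under the hypothesis of b), pull back the products of $k$ curves in
$S$ with $S^{n-k}$. As in [V], one sees that $X$ is swept out by
algebraically coisotropic subvarieties of each codimension $k\le n$.

\sect{6. Systems which do not separate}

We end with two examples, both with two degrees of freedom and rational
Hamiltonians.

\sub{6.a. The phase space matters.} On $(\C^*)^4$, take
\[
\omega=\sum_{i,j=1}^2a_{ij}\,d\log x_i\wedge d\log y_j,\qquad
\pi=(y_1,y_2),
\]
where the $a_{ij}$ are linearly independent over $\Q$ and
$\det(a_{ij})\ne0$. This system is algebraically completely integrable.
If it had a separation of variables, a general product of curves would
give an algebraic Lagrangian surface $\Lambda$ on which both $x$ and $y$
are generically \'etale.

On the smooth part of $\Lambda$, the classes of the forms
$d\log x_i\wedge d\log y_j$ lie in $(2\pi i)^2H^2(\Q)$. Their
combination with coefficients $a_{ij}$ vanishes, so each class vanishes.
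Logarithmic forms inject into cohomology [De], so each form vanishes. As
$dx_1,dx_2$ are independent, this gives $dy_j=0$, a contradiction. Thus
the rationality of the coefficients in Corollary (2.4) c) cannot simply
be dropped.

\sub{6.b. Liouville integrability is not enough.} Let $l_1,\dots,l_5$ be
general affine linear functions on $\C^2$. Put
\[
\alpha_1=\sum a_j\,d\log l_j,\qquad \alpha_2=\sum c_j\,d\log l_j,
\]
with the $a_j$ linearly independent over $\Q$ and the $c_j$ general. The
equation $p\cdot dq=H_1\alpha_1+H_2\alpha_2$ defines two commuting
rational functions on $T^*\C^2$, whose level sets are open in $\C^2$.

Suppose that this system separates. Choose a rational function $s_i$ on
$S_i$ which is not constant on the spectral curves. Then $s_1,s_2,H_1,
H_2$ are local coordinates, and $\psi_i^*\sigma_i$ involves only $s_i$
and $H$. Contracting (1.1) with $\partial/\partial H_1$, we find that
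$\alpha_1=\beta_1(s_1)ds_1+\beta_2(s_2)ds_2$ on a level set. Centre the
$s_i$ at a general point. The algebraic functions
\[
f_j=\frac{l_j(s_1,s_2)\,l_j(0,0)}{l_j(s_1,0)\,l_j(0,s_2)}
\]
then satisfy $\sum a_j\,d\log f_j=0$. Taking residues on a smooth
projective model shows that the $f_j$ have no zeroes or poles, and so
are constant.

The operator $\partial_{s_1}\partial_{s_2}$ thus annihilates all five
functions $\log l_j$. Written in the coordinates $q$, this says that the
five covectors $dl_j/l_j$ lie on a conic through the origin. For general
$l_j$ this fails on a dense open subset of $\C^2$. The system therefore
has no separation of variables.

\sect{Bibliography}
\begingroup\small\parskip=0pt
\begin{list}{}{\leftmargin=3.6em\labelwidth=3.1em\itemsep=1pt}
\item[{[A]}] V.I. Arnold, {\it Mathematical methods of classical
mechanics}, 2nd ed., Springer, 1989.
\item[{[AHH]}] M.R. Adams, J. Harnad and J. Hurtubise, {\it Darboux
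coordinates and Liouville--Arnold integration in loop algebras}, Comm.
Math. Phys. {\bf155} (1993), 385--413.
\item[{[B2]}] {\it The second Betti number of hyperk\"ahler manifolds in
high dimensions}, preprint, arXiv:2612.20935.
\item[{[BBD]}] A. Beilinson, J. Bernstein and P. Deligne, {\it Faisceaux
pervers}, Ast\'erisque {\bf100} (1982).
\item[{[BS]}] T. Beckmann and J. Song, {\it Second Chern class and
Fujiki constants of hyperk\"ahler manifolds}, arXiv:2201.07767.
\item[{[COT]}] Y. Cao, G. Oberdieck and Y. Toda, {\it Gopakumar--Vafa
type invariants of holomorphic symplectic 4-folds}, arXiv:2201.10878.
\item[{[De]}] P. Deligne, {\it Th\'eorie de Hodge II, III}, Publ. Math.
IH\'ES {\bf40} (1971), 5--57; {\bf44} (1974), 5--77.
\item[{[Di]}] J. Dixmier, {\it Enveloping algebras}, Amer. Math. Soc.,
1996.
\item[{[EGL]}] G. Ellingsrud, L. G\"ottsche and M. Lehn, {\it On the
cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom.
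{\bf10} (2001), 81--100.
\item[{[Fu]}] W. Fulton, {\it Intersection theory}, 2nd ed., Springer,
1998.
\item[{[H]}] J. Hurtubise, {\it Integrable systems and algebraic
surfaces}, Duke Math. J. {\bf83} (1996), 19--50.
\item[{[HM1]}] J. Hurtubise and E. Markman, {\it Rank 2 integrable
systems of Prym varieties}, Adv. Theor. Math. Phys. {\bf2} (1998),
633--695.
\item[{[HM2]}] J. Hurtubise and E. Markman, {\it Surfaces and the
Sklyanin bracket}, Comm. Math. Phys. {\bf230} (2002), 485--502.
\item[{[Hw]}] J.-M. Hwang, {\it Base manifolds for fibrations of
projective irreducible symplectic manifolds}, Invent. Math. {\bf174}
(2008), 625--644.
\item[{[KL]}] Y.-H. Kiem and J. Li, {\it Localizing virtual cycles by
cosections}, J. Amer. Math. Soc. {\bf26} (2013), 1025--1050.
\item[{[Li]}] Z. Liu, {\it Smoothness criterion for Fano orbifolds and
bases of Lagrangian fibrations}, arXiv:2610.20496.
\item[{[Ma1]}] D. Matsushita, {\it Equidimensionality of Lagrangian
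fibrations on holomorphic symplectic manifolds}, Math. Res. Lett.
{\bf7} (2000), 389--391.
\item[{[Ma2]}] D. Matsushita, {\it Higher direct images of dualizing
sheaves of Lagrangian fibrations}, Amer. J. Math. {\bf127} (2005),
243--259.
\item[{[Ma3]}] D. Matsushita, {\it On deformations of Lagrangian
fibrations}, in ``K3 surfaces and their moduli'', Progr. Math. {\bf315}
(2016), 237--243.
\item[{[Mu]}] D. Mumford, {\it Rational equivalence of 0-cycles on
surfaces}, J. Math. Kyoto Univ. {\bf9} (1969), 195--204.
\item[{[N]}] B.C. Ng\^o, {\it Decomposition theorem and abelian
fibration}, in ``On the stabilization of the trace formula'',
International Press, 2011.
\item[{[O]}] OpenAI, {\it Projective-space bases of Lagrangian
fibrations}, preprint, September 2026.
\item[{[Sk]}] E.K. Sklyanin, {\it Separation of variables. New trends},
Progr. Theoret. Phys. Suppl. {\bf118} (1995), 35--60.
\item[{[V]}] C. Voisin, {\it Triangle varieties and surface
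decomposition of hyper-K\"ahler manifolds}, arXiv:1810.11848.
\end{list}
\endgroup

\end{document}
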